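\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\tR}{\widetilde{\mathbb{R}}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Pin}{\mathrm{Pin}(2)}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\title[Spin 4-Manifolds and $SO(3)$-Monopoles]{Intersection Forms of Spin 4-Manifolds and $SO(3)$-Monopoles}
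\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hopkins, Lin, Shi and Xu determined exactly which forms $2pE_8\oplus qH$ are excluded, as intersection forms of closed smooth spin 4-manifolds, by the nonexistence of Furuta--Mahowald classes. We exclude infinitely many more. If the first homology has no 2-torsion and $p$ is a positive multiple of 4, then $q\geq 2p+4$. In particular, the 11/8-Conjecture holds for simply connected manifolds whose signature is at most 64 in absolute value.

The proof compares two computations of the Seiberg--Witten invariant of the spin structure. One uses $\Pin$-equivariant $KO$-theory. The other uses $SO(3)$-monopoles, and rests on a proof, without gluing theory, of a form of the multiplicity conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The geography problem for spin 4-manifolds}
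By Freedman's theorem \cite{Freedman}, the intersection form determines a closed simply connected smooth 4-manifold up to homeomorphism. The corresponding existence problem is open.

\begin{quest}\label{q:geography}
Which unimodular forms are intersection forms of closed simply connected smooth 4-manifolds?
\end{quest}

Donaldson \cite{Don83} answered this for definite forms. Odd indefinite forms are realized by connected sums of projective planes with both orientations. The remaining forms are even, and belong to spin manifolds. Write $E_8$ for the negative definite $E_8$ form and $H$ for the hyperbolic plane. With a suitable orientation, a closed smooth spin 4-manifold has intersection form $2pE_8\oplus qH$ for some $p,q\geq0$. Connected sums of $K3$ and $S^2\times S^2$ realize every pair with $q\geq 3p$.

\begin{conj}[The $\frac{11}{8}$-Conjecture, Matsumoto \cite{Matsumoto}]\label{conj}
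Every closed smooth spin 4-manifold satisfies $q\geq 3p$.
\end{conj}

Donaldson \cite{Don86,Don87} proved the case $p=1$ when $H_1$ has no 2-torsion. Furuta \cite{Furuta} proved $q\geq 2p+1$ for all $p\geq1$. After refinements by several authors, including Schmidt \cite{Schmidt} and Furuta--Kametani \cite{FK}, the best known bound is the following.

\begin{thm}[Hopkins--Lin--Shi--Xu \cite{HLSX}]\label{thm:HLSX}
If a closed smooth spin 4-manifold has intersection form $2pE_8\oplus qH$ with $p\geq2$, then
\[
q\geq\begin{cases}2p+2& p\equiv1,2,5,6\pmod 8,\\ 2p+3& p\equiv 3,4,7\pmod 8,\\ 2p+4& p\equiv0\pmod 8.\end{cases}
\]
\end{thm}

\subsection{Furuta--Mahowald classes}
Let $\Pin$ act on $\mathbb H$ by left multiplication and on $\tR$ by the sign character of $\Pin/S^1$. Write $a_V\colon S^0\to S^V$ for the Euler class of a representation $V$. The Bauer--Furuta invariant of a spin structure \cite{Furuta,BF} is a stable $\Pin$-map
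\begin{equation}\label{eq:FM}
\gamma\colon S^{p\mathbb H}\longrightarrow S^{q\tR}\qquad\text{with}\qquad \gamma\circ a_{p\mathbb H}=a_{q\tR}.
\end{equation}
Any such map is called a \emph{Furuta--Mahowald class of level $(p,q)$}. The main theorem of \cite{HLSX} says that, for $p\geq2$, one exists if and only if the inequality of Theorem~\ref{thm:HLSX} holds. So the nonexistence of these classes cannot exclude any further form.

Jones had conjectured a 4-periodic answer, with $2p+4$ for every $p\equiv0\pmod4$. Schmidt \cite{Schmidt} claimed the case $p=4$, and for a time the corresponding case of Conjecture~\ref{conj} was regarded as known \cite{Bauer}. However, \cite{HLSX} found an error in that computation and constructed a class of level $(p,2p+3)$ for every $p\equiv4\pmod8$. This left $8E_8\oplus 11H$ as the first open case.

\subsection{Main theorem}
We show that these exceptional classes do not come from simply connected manifolds. Thus Jones's inequality, which fails for maps, holds for such manifolds.

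\begin{thm}\label{thm:main}
Let $X$ be a closed smooth spin 4-manifold with intersection form $2pE_8\oplus qH$, where $p\geq2$. If $H_1(X;\Z)$ has no 2-torsion, then
\[
q\geq\begin{cases}2p+2& p\equiv1,2\pmod 4,\\ 2p+3& p\equiv 3\pmod 4,\\ 2p+4& p\equiv0\pmod 4.\end{cases}
\]
\end{thm}

\begin{cor}
Conjecture~\ref{conj} holds for simply connected manifolds with $|\operatorname{sign}|\leq64$. Consequently Question~\ref{q:geography} is settled for all forms of rank less than $104$.
\end{cor}

\begin{proof}
For $p=1,2,3,4$, Donaldson's theorem and Theorem~\ref{thm:main} give $q\geq3,6,9,12$. For $p\geq5$ the rank $16p+2q$ is at least $104$.
\end{proof}

Previously, the least undecided rank was $86$.

\begin{rem}
Theorem~\ref{thm:main} improves Theorem~\ref{thm:HLSX} by one, for each $p\equiv4\pmod8$. It falls short of Conjecture~\ref{conj}: the slope is still $\frac{10}8$, and the form $10E_8\oplus12H$ remains undecided. When $H_1$ has 2-torsion, our argument controls only a sum over an even number of spin structures, and gives no improvement.
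\end{rem}

\subsection{Summary of techniques}
\begin{enumerate}[leftmargin=*]
\item A class of level $(p,2p+3)$ exists, but it forces the Seiberg--Witten invariant of the spin structure to have 2-adic valuation exactly $p-3$. This is a rigidity statement in the line of \cite{MS,Baraglia}. It combines the $K$-theoretic divisibility of Bauer--Furuta \cite{BF} with a $KO$-theory computation from \cite{HLSX}.

\item The $SO(3)$-monopole cobordism of Pidstrigach--Tyurin \cite{PT}, developed by Feehan--Leness \cite{FL1,FL2}, gives linear relations among Seiberg--Witten invariants. Feehan, Kronheimer, Leness and Mrowka \cite{FKLM} used this mechanism to explain relations predicted in \cite{MMP}. They assumed the \emph{multiplicity conjecture} \cite[Conjecture~3.1]{FKLM}: each Seiberg--Witten stratum of the Uhlenbeck compactification contributes a multiple of its invariant. Feehan and Leness \cite{FL3} derive this, with a much more precise formula, from a gluing hypothesis. We prove the form of the conjecture that we need without gluing. We use a large space of perturbations that, like holonomy perturbations \cite{Don87}, pass to the limit under bubbling. The contribution then depends only on a homology class in $\CP^\infty$.

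\item For $p=4$ the simplest cobordism has negative dimension. We raise the instanton number and insert classes of surfaces, in a way suggested by Donaldson's use of the intersection form modulo 2 in \cite{Don86}. Blowing up makes the surfaces disjoint, so that no contribution involving bubbles has to be evaluated.
\end{enumerate}

\subsection{Summary of contents}
Section~\ref{sec:outline} divides the proof into four steps and states the result of each. Section~\ref{sec:prelim} sets up the monopole equations. Sections~\ref{sec:step1}--\ref{sec:step34} carry out the steps, and Appendix~\ref{app} contains two 2-adic computations.

\section{Outline of Proof for Main Theorem}\label{sec:outline}

\subsection{Reduction and notation}
By Theorem~\ref{thm:HLSX}, it suffices to exclude $q=2p+3$ for $p\equiv4\pmod8$. Surgery on loops representing a basis of $H_1/\text{torsion}$, with suitable framings, preserves the spin condition, the form and the torsion of $H_1$. So we assume, for a contradiction, that
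\begin{equation}\label{eq:assume}
\text{$X$ is connected and spin, $H_1(X;\Z)$ has odd order, $p\equiv4\ (\mathrm{mod}\ 8)$, $q=2p+3$.}
\end{equation}

We write $\nu$ for the 2-adic valuation and identify $H_2$ with $H^2$. For a spin$^c$ structure $\s$ on a manifold with $b_1=0$ and $b^+$ odd, let $\ind(\s)$ be the complex index of the Dirac operator, and put
\[D(\s)=\ind(\s)-\tfrac12(1+b^+).\]
The Seiberg--Witten moduli space has dimension $2D(\s)$, and $SW(\s)=0$ if $D(\s)<0$.

Let $\s_x$ be the spin structure of $X$ twisted by $x\in H^2(X;\Z)$. Then
\[\ind(\s_x)=2p+\tfrac12x^2,\qquad D(\s_x)=p-2+\tfrac12x^2.\]
Set $m=SW(\s_0)$.

\subsection{Step 1: the invariant of the spin structure}
\begin{prop}\label{prop:valuation}
Assume \eqref{eq:assume}.
\begin{enumerate}[label=(\roman*)]
\item If $D(\s_x)>0$, then $SW(\s_x)$ is even.
\item If $x^2\geq0$, then $2^{p-3}$ divides $SW(\s_x)$.
\item $2^{p-2}$ does not divide $m$.
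\end{enumerate}
\end{prop}

\subsection{Step 2: a relation among Seiberg--Witten invariants}\label{sec:setting}
Let $Z$ be a closed connected oriented smooth 4-manifold such that $H_1(Z;\Z)$ has odd order and $b^+\geq3$ is odd. Fix a spin$^c$ structure $W=W^+\oplus W^-$. Fix also a Hermitian bundle $E$ of rank two such that $c_1(E)$ is odd on some embedded sphere. Put
\[
\delta=-p_1(\su(E))-\tfrac32(1+b^+),\qquad n=\delta+\ind(W\otimes E)-1,
\]
and let $\Gamma\subset H^2(Z;\Z)$ be the orthogonal complement of $c_1(E)$. Every spin$^c$ structure has the form $\s=W\otimes L$. With $L'=\det E\otimes L^{-1}$, define
\[
\ell(\s)=c_2(E)-c_1(L)\cdot c_1(L'),\qquad N(\s)=\ind(W\otimes L').
\]

\begin{thm}\label{thm:relation}
Suppose that $0\leq J\leq n$ and $J>\delta$. There are multilinear maps $\Theta_\s\colon\Gamma^J\to\Z$ (integers, if $J=0$) with the following properties. Only finitely many are nonzero, and $\Theta_\s=0$ if $\ell(\s)<0$. For each $\alpha=(\alpha_1,\dots,\alpha_J)$:
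\begin{enumerate}[label=(\roman*)]
\item $\sum_\s\Theta_\s(\alpha)=0$.
\item $\Theta_\s(\alpha)$ is an integer multiple of $SW(\s)$.
\item If an orientation-preserving diffeomorphism $\varphi$ of $Z$ negates $c_1(W)$ and $c_1(E)$, then $\Theta_{\varphi^*\bar\s}(\varphi^*\alpha)=\pm\Theta_\s(\alpha)$.
\item If $\ell(\s)=0$ and $D(\s)\geq0$, then
\[\Theta_\s(\alpha)=C_\s\,SW(\s)\prod_j\bigl(c_1(L)\cdot\alpha_j\bigr),\]
where the integer $C_\s$ is independent of $\alpha$ and congruent to $\binom{N(\s)+D(\s)-1}{D(\s)}$ modulo $2$.
\item If more than $\ell(\s)$ entries of $\alpha$ are orthogonal to $c_1(L)$ and to one another, then $\Theta_\s(\alpha)=0$.
\end{enumerate}
\end{thm}

\subsection{Steps 3 and 4: one more factor of two}
We apply Theorem~\ref{thm:relation} to a blow-up of $X$. The structures with $x=0$ contribute an odd multiple of $m$. The others come in pairs, and each pair contributes a multiple of $2^{p-2}$. This gives the next two results.

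\begin{prop}\label{prop:large}
Assume \eqref{eq:assume}. If $p\geq12$, then $2^{p-2}$ divides $m$.
\end{prop}

\begin{prop}\label{prop:four}
Assume \eqref{eq:assume}. If $p=4$, then $4$ divides $m$.
\end{prop}

Each contradicts Proposition~\ref{prop:valuation}(iii), and Theorem~\ref{thm:main} follows.

\section{Preliminaries}\label{sec:prelim}
We work in the setting of Section~\ref{sec:setting}, and fix a Sobolev exponent $r>4$.

\subsection{The monopole equations}
For $\ell\geq0$, let $E_\ell$ have determinant $\det E$ and second Chern number $c_2(E)-\ell$. A \emph{background} consists of a metric, a Clifford multiplication $\rho$ and a spin$^c$ connection on $W$, and a connection on $\det E$.

Let $\mathcal C_\ell$ be the space of $L^r_2$ pairs $(A,\Phi)$, where $A$ is a connection on $\su(E_\ell)$ and $\Phi$ is a section of $W^+\otimes E_\ell$. The background lifts $A$ to $E_\ell$. Let $\mathcal V_\ell$ be the space of $L^r_1$ sections of
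\[(W^-\otimes E_\ell)\oplus\bigl(\su(W^+)\otimes\su(E_\ell)\bigr).\]
Neither space depends on the background. The $SO(3)$-monopole map \cite{FL1} is
\[
\mathfrak F(A,\Phi)=\bigl(\mathcal D_A\Phi,\ \rho(F_A^+)-(\Phi\Phi^*)_{00}\bigr)\in\mathcal V_\ell .
\]
Here $F_A$ is the trace-free curvature and $(\;)_{00}$ is the projection to $\su(W^+)\otimes\su(E_\ell)$. One has $\langle(\Phi\Phi^*)_{00}\Phi,\Phi\rangle\geq\frac14|\Phi|^4$.

The map $\mathfrak F$ is equivariant for the group $\widetilde{\mathcal G}_\ell$ of unitary $L^r_3$ automorphisms of $E_\ell$ with constant determinant. Let $\mathcal G_\ell$ be the subgroup of determinant one, and let $\T=\widetilde{\mathcal G}_\ell/\mathcal G_\ell$, a circle.

For $\Phi\neq0$, let $E'\subset E_\ell$ be the smallest parallel subbundle such that $\Phi$ lies in $W^+\otimes E'$. There are two cases.
\begin{itemize}
\item The pair is \emph{free} if $E'=E_\ell$. Its stabilizer in $\widetilde{\mathcal G}_\ell$ is trivial.
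\item The pair is \emph{abelian of type $\s=W\otimes L$} if $E'=L$ is a line bundle. Then $E_\ell=L\oplus L'$ and $\ell=\ell(\s)$. The stabilizer is $\{\operatorname{diag}(1,\zeta)\}\cong\T$.
\end{itemize}
On abelian pairs, $\mathfrak F$ is the Seiberg--Witten map of $\s$, perturbed by a fixed 2-form. Their gauge equivalence classes form a space $\mathcal B_\s$. It is the quotient by $S^1$ of a Coulomb slice with the locus $\Phi=0$ removed, so $\mathcal B_\s\simeq\CP^\infty$. Let $u$ generate $H^2(\mathcal B_\s)$.

Call a background \emph{admissible} if no $\su(E_\ell)$ carries a reducible anti-self-dual connection. These bundles have no flat connections, because they are nontrivial on a sphere. Moreover $H^1(Z;\Z/2)=0$ and $b^+>1$. So the generic metrics theorem applies (\cite{FU}, \cite[\S4.3]{DK}, \cite[\S2]{KM}), and gives two facts.
\begin{itemize}
\item Any two admissible backgrounds are joined by a path of admissible backgrounds.
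\item A generic metric is admissible, and its anti-self-dual moduli spaces on the $\su(E_\ell)$ are manifolds of dimension $2\delta-8\ell$.
\end{itemize}

\subsection{Perturbations}
\begin{df}
A \emph{perturbation space} is a separable Banach space $P$ with maps $(t,A,\Phi)\mapsto\pp_t(A,\Phi)\in\mathcal V_\ell$, one for each $\ell$. The maps are defined and smooth for pairs of class $L^r_1$, linear in $t\in P$, and gauge equivariant. We require the following.
\begin{enumerate}[label=(P\arabic*)]
\item $\|\pp_t(A,\Phi)\|_{L^\infty}\leq C\|t\|$, and $\pp_t(A,0)=0$.
\item Let $t_i\to t$, and let $(A_i,\Phi_i)$ be pairs on $E_\ell$ with $\Phi_i$ bounded in $L^r$. Suppose that, after bundle isomorphisms off a finite set $S$, they converge weakly in $L^r_{1,\loc}(Z\setminus S)$ to an $L^r_1$ pair $(A,\Phi)$ on some $E_{\ell'}$. Then $\pp_{t_i}(A_i,\Phi_i)\to\pp_t(A,\Phi)$ in $L^r_{1,\loc}(Z\setminus S)$.
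\item If $(A,\Phi)\in\mathcal C_\ell$ and $\Phi\neq0$, the image of $t\mapsto\pp_t(A,\Phi)$ is the subspace of $\mathcal V_\ell$ fixed by the stabilizer of the pair. On abelian pairs, this map locally has a linear right inverse depending continuously on the pair.
\end{enumerate}
\end{df}

The direct sum of two perturbation spaces is again one. The derivative of $\pp_t$ on $\mathcal C_\ell$ is compact, since it factors through $L^r_1$.

\begin{lem}\label{lem:pert}
Perturbation spaces exist.
\end{lem}

\begin{proof}
Fix any background, and let $R=(1+\nabla_A^*\nabla_A)^{-1}$ act on sections of $E_\ell$. For $A$ of class $L^r_1$, this operator maps $L^r$ to $L^r_2$. It is smooth in $A$, with derivatives bounded on bounded sets. By Kato's inequality it is a contraction on $L^2$ and on $L^r$.

Choose a countable set of smooth sections $\kappa$ of $(W^+)^*$, and a countable set of smooth real functions $\chi$ that includes $1$. Take all of them bounded by $1$, and let each set have dense span in $C^0$. Enumerate as $f_1,f_2,\dots$ all expressions
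\[R\chi_kR\cdots\chi_1R\,\kappa(\Phi),\qquad k\geq0,\]
and put $\hat f_i=(1+|f_i|^2)^{-1/2}f_i$. For $t=(\psi_i,\omega_{ij})$, with $\psi_i\in L^r_1(W^-)$ and $\omega_{ij}\in L^r_1(\operatorname{End}W^+)$, define
\[
\pp_t(A,\Phi)=\Bigl(\sum_i\psi_i\otimes\hat f_i,\ \sum_{i,j}\bigl(\omega_{ij}\otimes\hat f_i\hat f_j^*\bigr)_{00}\Bigr).
\]
Let $c_i\geq1$ bound $\hat f_i\in L^r_1$ and its first $i$ derivatives on the ball of radius $i$, in the space of $L^r_1$ pairs on each of $E_0,\dots,E_i$. Define $P$ by the norm
\[\|t\|=\sum c_i\|\psi_i\|+\sum c_ic_j\|\omega_{ij}\|.\]
Then $\pp$ is smooth and (P1) holds.

For (P2), suppose that $g_i\to g$ in $L^2(Z)$. The sections $R_{A_i}g_i$ have bounded covariant $L^2_1$ norm, so they are bounded in $L^4$. Hence a subsequence converges strongly in $L^2(Z)$ and weakly in $L^2_{1,\loc}(Z\setminus S)$. The limit solves $(1+\nabla_A^*\nabla_A)f=g$ weakly off $S$. Since sections supported off $S$ are dense in $L^2_1(Z)$, the limit is $R_Ag$.

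As $\Phi_i\to\Phi$ in $L^2$, induction on $k$ gives $f_j(A_i,\Phi_i)\to f_j(A,\Phi)$ in $L^2$ for each $j$. Interior estimates and the contraction property bound these sections in $L^r_2$ on compact subsets of $Z\setminus S$, uniformly in $i$ and $j$. So they converge in $C^1_\loc$, and (P2) follows by dominated convergence in the two series.

For (P3), let $\Pi$ be the orthogonal projection onto the closed span of the sections $\chi f_i$ in $L^2(E_\ell)$. This span is invariant under $R$ and under multiplication by functions, so $\Pi$ commutes with these self-adjoint operators. Thus $\Pi$ is a bundle endomorphism. It commutes with $\nabla_A^*\nabla_A$ and with the commutators of this operator with functions, so it is parallel. Its image contains $\kappa(\Phi)$ for every $\kappa$, and therefore equals $L^2(E')$.

The operator $R^2\colon L^2(E')\to C^0(E')$ is bounded and has dense image. It follows that finitely many of the $f_i$ span $E'$ at every point of $Z$. If $E'=E_\ell$, this makes $t\mapsto\pp_t$ surjective. If $E'=L$, the image is the abelian part of $\mathcal V_\ell$, and division by the finite sum $\sum|\hat f_i|^2$ gives the right inverse.
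\end{proof}

\subsection{Compactness and regularity}
A \emph{family} is an oriented finite-dimensional manifold $B$ that smoothly parametrizes admissible backgrounds and elements $t\in P$. Let $\M_{\ell,B}$ be the parametrized space of solutions of
\[\mathfrak F(A,\Phi)=\pp_t(A,\Phi)\]
on $E_\ell$, modulo $\mathcal G_\ell$. Let $M_{\s,B}\subset\M_{\ell(\s),B}$ consist of the abelian solutions of type $\s$. By (P1), the solutions with $\Phi=0$ are the anti-self-dual connections. Put
\[\Mb_B=\coprod_{\ell\geq0}\M_{\ell,B}\times\Sym^\ell Z .\]

A point $\xi=([A,\Phi],\mathbf x)$ of $\Mb_B$ defines a signed measure $\mathsf c(\xi)=c_2(A)+\sum_{x\in\mathbf x}\delta_x$ of total mass $c_2(E)$. Here $c_2(A)$ is the Chern--Weil form. A sequence converges to $\xi$ if the parameters converge, the measures converge weakly, and the pairs converge in $L^r_{2,\loc}(Z\setminus\mathbf x)$ after determinant-preserving isomorphisms. This is the usual metrizable Uhlenbeck topology (\cite[\S4.4]{DK}, \cite[\S4]{FL1}). The circle $\T$ acts on $\Mb_B$.

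\begin{prop}\label{prop:compact}
The maps $\Mb_B\to B$ and $M_{\s,B}\to B$ are proper. Over a compact subset of $B$, only finitely many $\ell$ and $\s$ occur.
\end{prop}

\begin{proof}
Work over a compact subset of $B$. By (P1), both components of $\mathfrak F(A,\Phi)$ are uniformly bounded on solutions. Pair $\mathcal D_A\Phi$ with $\mathcal D_A(|\Phi|^{2j}\Phi)$ and use the Weitzenb\"ock formula. This gives
\[
\int|\Phi|^{2j}|\nabla_A\Phi|^2+|\Phi|^{2j+4}\ \leq\ C_j\int|\Phi|^{2j}|\nabla_A\Phi|+|\Phi|^{2j+2}.
\]
Hence $\Phi$ and $F_A^+$ are bounded in every $L^s$ with $s<\infty$, independently of $\ell$. The Chern--Weil formula now bounds $\ell$ and $\|F_A\|_{L^2}$.

For abelian solutions, the curvature bound leaves finitely many choices of $L$. The global Coulomb gauge then gives compactness, and limits have $\Phi\neq0$ by admissibility.

Now take any sequence of solutions on a fixed $E_\ell$. After passing to a subsequence, energy concentrates only at a finite set $S$. On a ball of small energy, Uhlenbeck's Coulomb gauge \cite{Uh82} makes the connection form $a$ small in $L^4$. The equations $d^*a=0$ and $d^+a+(a\wedge a)^+=F_A^+$ then give an interior $L^r_1$ bound on $a$. The Dirac equation gives one on $\Phi$. After patching gauges \cite{Uh82,Wehrheim}, a subsequence converges weakly in $L^r_{1,\loc}(Z\setminus S)$. The limit has $F_A\in L^2$, while $F_A^+$, $\Phi$ and $\mathcal D_A\Phi$ lie in $L^r$.

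We use the removal theorem of \cite[\S2]{Uh85}: an $L^2_{1,\loc}$ connection on a punctured 4-ball, with curvature small in $L^2$, is gauge equivalent to a small $L^2_1$ connection on the ball. In Coulomb gauge, the same elliptic estimate improves this to $L^r_1$. The Dirac equation holds across $S$ in the sense of distributions, so $\Phi\in L^r_1$ as well.

Since $F^+$ does not concentrate, the mass of $c_2$ lost at each point of $S$ is positive. It is an integer by the Chern--Simons argument of \cite[\S4.4]{DK}. Thus the limit lives on some $E_{\ell'}$. By (P2) it solves the equation, and the perturbation terms converge in $L^r_{1,\loc}$. Elliptic regularity in Coulomb gauge shows that the limit is of class $L^r_2$ and that the convergence holds in $L^r_{2,\loc}$. Finally, pass to a subsequence along which the points of $\Sym^\ell Z$ converge.
\end{proof}

Call a family \emph{regular} if the parametrized equation is transverse at every free solution, for all $\ell$, and its abelian part is transverse at every abelian solution. By (P3), both conditions hold when $t$ is allowed to range over all of $P$. So the Sard--Smale theorem provides regular points, and regular paths between them.

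Raising $\ell$ by one lowers the anti-self-dual index by $8$ and raises the real Dirac index by $2$. For a regular family we therefore have manifolds of dimensions
\begin{equation}\label{eq:dims}
\dim\bigl(\M^{\mathrm{free}}_{\ell,B}/\T\bigr)=\dim B+2n+1-6\ell,\qquad \dim M_{\s,B}=\dim B+2D(\s).
\end{equation}
We orient them using Donaldson's orientation of the anti-self-dual determinant line \cite{Don87} and the complex orientation of the Dirac index.

For a regular point we omit $B$ from the notation. Scaling $t$ to $0$ is a proper homotopy that meets no abelian solution with $\Phi=0$. Hence $\langle u^{D(\s)},[M_\s]\rangle=\pm SW(\s)$.

\subsection{Cohomology classes}
Let $h$ generate $H^2(B\T)$. We need to extend Donaldson's $\mu$-classes over $\Mb_B$. The usual extension relies on gluing, so we give a direct construction.

\begin{lem}\label{lem:mu}
There is a homomorphism $\mu\colon\Gamma\to H^2_\T(\Mb_B;\Z)$, natural under restriction of families, diffeomorphisms and complex conjugation, with the following properties.
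\begin{enumerate}[label=(\alph*)]
\item Let a surface $\Sigma$ represent $\alpha$. Where $\mathbf x$ is disjoint from $\Sigma$, the class $\mu(\alpha)$ is the slant product of $c_2$ of the universal bundle with $[\Sigma]$. In particular, on $M_{\s,B}\times\Sym^{\ell(\s)}(Z\setminus\Sigma)$,
\[\mu(\alpha)=(c_1(L)\cdot\alpha)(h-2u).\]
\item On the locus $\Phi=0$, the class $\mu(\alpha)$ is pulled back from nonequivariant cohomology.
\end{enumerate}
\end{lem}

\begin{proof}
We recall the Chern--Simons theory of $c_2$ for a unitary $C^1$ connection $A$ \cite{CS,Freed}. It assigns a Hermitian line $\mathcal L_\Sigma(A)$ to each smooth 2-cycle $\Sigma$. It also assigns a unit vector $cs_C(A)\in\mathcal L_{\partial C}(A)$ to each smooth 3-chain $C$. These are multiplicative in the chains, and are functorial and continuous in $A$. For a 4-chain $\Omega$,
\[cs_{\partial\Omega}(A)=\exp\Bigl(2\pi i\int_\Omega c_2(A)\Bigr).\]
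In a family, the first Chern class of $\mathcal L_\Sigma$ is the slant product in (a).

Fix a connection $A_*$ on $E$, and let $G$ be the Green operator of a fixed metric. For $\xi=([A,\Phi],\mathbf x)$, put
\[\beta_\xi=d^*G\bigl(\mathsf c(\xi)-c_2(A_*)\bigr),\qquad\text{so that}\qquad d\beta_\xi=\mathsf c(\xi)-c_2(A_*).\]
The 3-form $\beta_\xi$ is continuous off $\mathbf x$. There it depends continuously on $\xi$, because the measures converge weakly and their densities converge locally uniformly off $\mathbf x$. For a 3-chain $C$ in $Z\setminus\mathbf x$, set
\[\tau_C=cs_C(A)\otimes cs_C(A_*)^{-1}\cdot\exp\Bigl(-2\pi i\int_C\beta_\xi\Bigr).\]
If $C$ is a cycle, it bounds in $Z$, since $H_3(Z)=0$. Then $\tau_C=1$, since the point masses are integers. So $\tau_C$ depends only on $\partial C$.

Since $H_2(Z\setminus\mathbf x)=H_2(Z)$, the vectors $\tau_C$ canonically identify the lines $\mathcal L_\Sigma(A)\otimes\mathcal L_\Sigma(A_*)^{-1}$, for all cycles $\Sigma$ in $Z\setminus\mathbf x$ representing $\alpha$. The identifications are continuous in $\xi$ and multiplicative in $\alpha$.

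Scalars act on these lines with weight $c_1(E)\cdot\alpha=0$. The stabilizers in $\mathcal G_\ell$ are trivial or $\{\pm1\}$, so we obtain a $\T$-equivariant line bundle on $\Mb_B$. Let $\mu(\alpha)$ be its first Chern class. The auxiliary choices vary in a connected set, so they do not affect $\mu(\alpha)$, and naturality follows. Part (b) holds because, where $\Phi=0$, the stabilizer in $\widetilde{\mathcal G}_\ell$ consists of the scalars.

On the abelian locus, with a suitable sign of $u$, the universal bundle has Chern roots $c_1(L)+u$ and $c_1(L')+h-u$. Since $c_1(L')\cdot\alpha=-c_1(L)\cdot\alpha$, the formula in (a) follows.
\end{proof}

\section{Step 1: The Invariant of the Spin Structure}\label{sec:step1}
In this section we prove Proposition~\ref{prop:valuation}. Put $l=p+1$, so that $l$ is odd and $q=2l+1$. Let $u$ generate $H^2(\CP^\infty)$, and identify $K$-theory classes with their Chern characters. Put $w=e^u$ and $y=w-2+w^{-1}$. Since $u^l$ is an odd function of $u$, there is a power series $\lambda$ with
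\[u^l=(w-w^{-1})\lambda(y),\qquad \lambda(y)=\sum_i\lambda_iy^i\in\mathbb Q[[y]].\]
Lemma~\ref{lem:lambda} shows that
\begin{equation}\label{eq:lambda}
\nu(\lambda_i)\geq3-p\quad\text{for }i\leq p-1,\qquad \nu(\lambda_{p-2})=3-p .
\end{equation}

\subsection{Divisibility}
We use the following result of \cite[\S3]{BF}. Suppose that $I=\ind(\s)>l$. Under the connecting isomorphism, the $S^1$-equivariant Bauer--Furuta class corresponds to a class $\beta\in\pi^{2l}(\CP^{I-1})$ with Hurewicz image $\pm SW(\s)u^l$. In particular,
\[SW(\s)\,u^l\in K(\CP^{I-1}).\]

If $D(\s)>0$, then $I-1\geq l+1$. Since $u^l=(w-1)^l-\frac l2(w-1)^{l+1}+\cdots$, part (i) follows.

If $I\geq2p$, restrict to $\CP^{2p-1}$. Its $K$-theory is free over $\Z[y]/(y^p)$ on $1$ and $w$, and
\[u^l=2\lambda(y)\,w-(y+2)\lambda(y).\]
So $SW(\s)\cdot2\lambda(y)$ and $SW(\s)(y+2)\lambda(y)$ are integral modulo $y^p$. Subtracting, we find that $SW(\s)\lambda_{p-2}\in\Z$. Part (ii) follows from \eqref{eq:lambda}.

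\subsection{Indivisibility}
Let $V=p\mathbb H$, $U=2l\tR$ and $C_2=\Pin/S^1$. We use \cite[Lemma~6.2]{HLSX}, which states that for $k\geq1$ the Euler class of $(8k+2)\tR$ is nonzero in the $\Pin$-equivariant $KO$-theory of $S(4k\mathbb H)$. For $p=4k$, this says that
\begin{equation}\label{eq:KO}
a_U\neq0\quad\text{in}\quad KO^U_{\Pin}(S(V)).
\end{equation}

By \eqref{eq:FM}, the maps $a_U$ and $\gamma$ extend to a map between the cofiber sequences
\[
S(V)_+\to S^0\to S^V\qquad\text{and}\qquad C_{2+}\wedge S^U\to S^U\to S^{U+\tR}.
\]
By the Wirthm\"uller isomorphism, the map of first terms is a class
\[\beta\in[S(V)_+,S^U]^{S^1}=\pi^{2l}(\CP^{2p-1})\]
whose transfer is $\tr\beta=a_U|_{S(V)}$. After restriction to $S^1$, the connecting map of the second sequence is $(1,-1)\colon S^q\to S^q\vee S^q$. So $\beta$ corresponds to $\pm\gamma$ under the connecting isomorphism, and its Hurewicz image is $\pm mu^l$.

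Next, $KO^{2l+1}(\CP^{2p-1})=0$. Indeed, $2l+1\equiv3\pmod8$, so the only contributions to the Atiyah--Hirzebruch spectral sequence are the classes $u^i$ modulo 2 with $i\equiv2\pmod4$. Each is killed by $d_2=Sq^2$. The Wood sequence now shows that complexification is injective on $KO^{2l}(\CP^{2p-1})$. So classes in this group are determined by their Chern characters.

The element $j\in\Pin$ sends $u$ to $-u$ and preserves the orientation of $U$. It therefore acts by $-1$ on any class $\epsilon$ whose character is a multiple of $u^l$. Since $\tr\circ j^*=\tr$, every such class satisfies
\begin{equation}\label{eq:two}
2\tr\epsilon=0.
\end{equation}
The same holds after localizing at 2.

Suppose that $2^{p-2}$ divides $m$. By \eqref{eq:lambda}, $\frac m2\,w\lambda(y)$ lies in $K(\CP^{2p-1})_{(2)}$. Let $\epsilon\in KO^{2l}(\CP^{2p-1})_{(2)}$ be its realification. Since $l$ is odd, the character of $\epsilon$ is
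\[\tfrac m2(w-w^{-1})\lambda(y)=\tfrac m2u^l.\]
Thus $\beta=\pm2\epsilon$ in 2-local $KO$-theory, and \eqref{eq:two} gives $\tr\beta=0$ after localization. But \eqref{eq:two} also gives $2\tr\beta=0$ before localization. Hence $\tr\beta=0$ in $KO$-theory, contradicting \eqref{eq:KO}. This proves (iii).\qed

\section{Step 2: A Relation among Seiberg--Witten Invariants}\label{sec:step2}
In this section we prove Theorem~\ref{thm:relation}. We use \v Cech cohomology and Borel--Moore homology, with integer coefficients \cite{Iversen}.

\subsection{Definition of the contributions}
For a regular family $B$, write
\[\Mb_B/\T=Y_B\sqcup F_B,\]
where $Y_B$ consists of the points whose pair is free. By Proposition~\ref{prop:compact}, the fixed set $F_B$ is closed. It is the topological disjoint union of the locus $\Phi=0$ and the spaces
\[F_{\s,B}=M_{\s,B}\times\Sym^{\ell(\s)}Z.\]

By \eqref{eq:dims}, the part of $Y_B$ at level $\ell$ has dimension $\dim B+2n+1-2\ell$. So the complement of the open level $\ell=0$ has codimension at least two. The fundamental class of that level therefore extends uniquely to a class
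\[[Y_B]\in H^{BM}_{\dim B+2n+1}(Y_B).\]

Fix $\alpha\in\Gamma^J$ and put $z=h^{n-J}\prod_j\mu(\alpha_j)$. Since $\T$ acts freely over $Y_B$, the class $z$ restricts to $H^{2n}(Y_B)$. Consider
\[\partial\bigl(z\cap[Y_B]\bigr)\in H^{BM}_{\dim B}(F_B).\]
Take its component on $F_{\s,B}$, push it forward to the manifold $M_{\s,B}$, and apply Poincar\'e duality. The result is a class
\[\theta_{\s,B}\in H^{2D(\s)}(M_{\s,B}).\]

\begin{lem}\label{lem:restrict}
Let $f\colon B\to\mathbb R$ be a submersion, and suppose that $B$ and $B'=f^{-1}(0)$ are both regular. Then $\theta_{\s,B}$ restricts to $\pm\theta_{\s,B'}$.
\end{lem}

\begin{proof}
For a locally compact space $T$ over $B$, consider restriction followed by the boundary map,
\[H^{BM}_i(T)\longrightarrow H_i^{BM}(T_{f>0})\longrightarrow H^{BM}_{i-1}(T_{f=0}).\]
Up to sign, this operation commutes with proper push-forward, restriction to open sets, boundary maps and cap products. On an oriented manifold where $0$ is a regular value of $f$, it is Poincar\'e dual to restriction. It sends $[Y_B]$ to $\pm[Y_{B'}]$, because this can be checked on the level $\ell=0$. The lemma follows.
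\end{proof}

Fix a background with a generic metric, and let $P$ be as in Lemma~\ref{lem:pert}. Choose linearly independent $t_0,t_1,\ldots\in P$ such that every affine space
\[B_i=t_0+\operatorname{span}(t_1,\dots,t_i),\qquad i\geq0,\]
is regular and $\bigcup B_i$ is dense. Each of these countably many conditions is residual in $P^{\mathbb N}$, so such a sequence exists. Using the regular point $B_0$, define
\[\Theta_\s(\alpha)=\langle\theta_{\s,B_0},[M_\s]\rangle .\]
This is the degree of the component of $\partial(z\cap[Y])$ on $F_\s$. It is multilinear in $\alpha$. It vanishes when $F_\s$ is empty, which covers all but finitely many $\s$, and all $\s$ with $\ell(\s)<0$.

\subsection{Proof of (i) and (v)}
Suppose that $z$ vanishes in the equivariant cohomology of a compact open piece of $F$. By continuity of \v Cech cohomology, applied to a compact approximation of the Borel construction, $z$ vanishes on an invariant neighborhood of that piece. The corresponding component of $\partial(z\cap[Y])$ is then zero.

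The locus $\Phi=0$ has dimension at most $2\delta<2J$, and is empty if $\delta<0$. By Lemma~\ref{lem:mu}(b), $z$ vanishes on it, so it contributes nothing. Since $\Mb/\T$ is compact, the total degree of $\partial(z\cap[Y])$ is zero. This proves (i).

For (v), let $\ell=\ell(\s)$, and suppose that $\alpha_1,\dots,\alpha_{\ell+1}$ are orthogonal to $c_1(L)$ and to one another. By tubing, we may represent them by disjoint surfaces $\Sigma_j$. The open sets $M_\s\times\Sym^\ell(Z\setminus\Sigma_j)$ cover $F_\s$. By Lemma~\ref{lem:mu}(a), $\mu(\alpha_j)$ vanishes on the $j$-th of them. So the product of these classes vanishes on $F_\s$, and $\Theta_\s(\alpha)=0$.

\subsection{Proof of (ii)}
Write $M_i=M_{\s,B_i}$. These manifolds are nested, and $M_0=M_\s$.

\begin{lem}\label{lem:colim}
The map $\varinjlim H_*(M_i)\to H_*(\mathcal B_\s)$ is an isomorphism.
\end{lem}

\begin{proof}
Let $(K,K')$ be a finite CW pair. Suppose that we have a map $K'\to M_i$ whose projection to $\mathcal B_\s$ extends to $b\colon K\to\mathcal B_\s$. We claim that, for large $i'$, the map extends to $K\to M_{i'}$, with projection homotopic to $b$ relative to $K'$. This shows that $\varinjlim M_i\to\mathcal B_\s$ is a weak equivalence, and the lemma follows.

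We work equivariantly on the Coulomb slice. The equation $\mathfrak F(b)=\pp_t(b)$ is linear in $t$. By (P3) and a partition of unity, it has a continuous solution $t\colon K\to P$ extending the given one on $K'$.

The linearization in $b$ is Fredholm, $\bigcup B_i$ is dense, and $K$ is compact. So for some $i_1\geq i$, the linearization in $b$ and in the directions of $B_{i_1}$ is surjective along $K$. Choose a continuous right inverse.

For large $i'\geq i_1$, there is a map $t'\colon K\to B_{i'}$ that agrees with $t$ on $K'$ and is as close to $t$ as we wish. The implicit function theorem, whose constants are uniform over $K$, corrects $(b,t')$ to a solution. The correction is small and continuous, lies in the image of the right inverse, and vanishes on $K'$. This proves the claim.
\end{proof}

We may assume that $D(\s)\geq0$, since otherwise $M_\s$ is empty. The class $[M_\s]$ maps to $SW(\s)$ times a generator of $H_{2D(\s)}(\mathcal B_\s)\cong\Z$. By Lemma~\ref{lem:colim}, there are $i$ and $g\in H_{2D(\s)}(M_i)$ such that $[M_\s]=SW(\s)\,g$ in $H_{2D(\s)}(M_i)$. Applying Lemma~\ref{lem:restrict} to $B_0\subset B_1\subset\dots\subset B_i$ gives
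\[\Theta_\s(\alpha)=\pm\langle\theta_{\s,B_i},[M_\s]\rangle=\pm SW(\s)\,\langle\theta_{\s,B_i},g\rangle .\]
This proves (ii).

\subsection{Proof of (iii)}
Take two regular points, possibly with different backgrounds and different perturbation spaces $P$ and $P'$. Join them by a regular path in $P\oplus P'$ over a path of admissible backgrounds. The two abelian moduli spaces are homologous in the moduli space of the path, by properness. By Lemma~\ref{lem:restrict}, the number $\langle\theta_\s,[M_\s]\rangle$ is therefore independent of the regular point, up to sign.

Since $H^2(Z;\Z)$ has no 2-torsion, the hypothesis gives $\varphi^*\overline W\cong W$ and $\varphi^*\overline E_\ell\cong E_\ell$. The map $(A,\Phi)\mapsto(\varphi^*\bar A,\varphi^*\bar\Phi)$ identifies our moduli space with the one for a transported background and perturbation. It takes $\s$ to $\varphi^*\bar\s$, $h$ to $-h$, and $\mu(\alpha_j)$ to $\mu(\varphi^*\alpha_j)$. This proves (iii).

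\subsection{Proof of (iv)}
This is the top-level link computation of \cite{FL2}; we recall the argument. Since $\ell(\s)=0$, a neighborhood of $M_\s$ in $\Mb$ involves no bubbles.

Along $M_\s$, the linearized equation splits according to the weights of $\T$. The part of weight zero is surjective, by regularity. Up to compact terms, the part of weight one is the sum of the Dirac operator on $W\otimes L'$ and the operator $d^*\oplus d^+$ on $L^{-1}\otimes L'$. These two operators extend over the whole Coulomb slice, which is equivariantly contractible. So their index bundles are multiples of line bundles, with first Chern classes $h-u$ and $h-2u$. The multiplicities are $N=N(\s)$ and some integer $N'$.

Add a finite-rank bundle $\Xi$ of weight one to make the linearization surjective. Near $M_\s$, the moduli space is then the zero set of an equivariant section of $\Xi$ over a disk bundle in a complex bundle $\mathcal N\to M_\s$. Here $\mathcal N-\Xi$ is the index bundle just described, and the section is transverse away from $M_\s$. Intersecting with a generic small sphere bundle gives
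\[
\Theta_\s(\alpha)=\pm\int_{\mathbb P(\mathcal N)}z\,e(\Xi)=\pm\operatorname*{Res}_{h=0}\int_{M_\s}\frac{z}{(h-u)^N(h-2u)^{N'}} .
\]
By Lemma~\ref{lem:mu}(a), this has the form stated in (iv), where $\pm C_\s$ is the coefficient of $u^{D(\s)}$ in
\[(1-u)^{-N}(1-2u)^{J-N'}.\]
Reducing modulo 2 completes the proof of Theorem~\ref{thm:relation}.\qed

\section{Steps 3 and 4: One More Factor of Two}\label{sec:step34}

\subsection{The choice of bundles}
Assume \eqref{eq:assume}. For integers $k,b\geq0$, let
\[Z=X\#(k+b+1)\overline{\CP^2},\]
with exceptional classes $e_0,\dots,e_{k+b}$. Choose $W$ and $E$ with
\[
c_1(W)=\sum_ie_i,\qquad c_1(E)=e_0+2\sum_{i>k}e_i,\qquad c_2(E)=k-b .
\]
Then $c_1(E)$ is odd on the sphere $e_0$, and $p_1(\su(E))=-1-4k$. The index theorem gives $\ind(W\otimes E)=4p-2b-k-1$. Hence
\begin{equation}\label{eq:deltan}
\delta=4k-3p-5,\qquad n=p-7-2b+3k .
\end{equation}

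Write $\s=(x,a)$ when $c_1(L)=x+\sum a_ie_i$ with $x\in H^2(X;\Z)$. Then
\begin{align}
\ell(\s)&=x^2+\sum_{i=1}^k(1-a_i^2)-\sum_{i>k}(a_i-1)^2-a_0(a_0-1),\label{eq:level}\\
D(\s)&=p-2+\tfrac12x^2-\sum_i\tfrac12a_i(a_i+1).\label{eq:D}
\end{align}
By the blow-up formula \cite{FS}, $SW(\s)=\pm SW(\s_x)$ whenever $D(\s)\geq0$.

Call $\s=(x,a)$ \emph{principal} if
\[x=0,\qquad a_0\in\{0,1\},\qquad a_i=\pm1\ \ (1\leq i\leq k),\qquad a_i=1\ \ (i>k).\]
Principal structures have $\ell(\s)=0$.

\begin{lem}\label{lem:principal}
The sum of $C_\s$ over the principal $\s$ with $D(\s)\geq0$ is congruent to $\binom{3p-3-2b}{p-2-b}$ modulo $2$.
\end{lem}

\begin{proof}
Suppose that exactly $j$ of $a_0,\dots,a_k$ equal $1$. Then
\[D(\s)=p-2-b-j,\qquad N(\s)=2p-b-(k+1-j).\]
By Theorem~\ref{thm:relation}(iv), the sum is congruent to
\[\sum_j\binom{k+1}{j}\binom{3p-4-2b-k}{p-2-b-j}.\]
Now apply Vandermonde's identity.
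\end{proof}

\begin{lem}\label{lem:pair}
For every $(x,a)$ and $\alpha$, the sum $\Theta_{(x,a)}(\alpha)+\Theta_{(-x,a)}(\alpha)$ is a multiple of $2\,SW(x,a)$.
\end{lem}

\begin{proof}
Complex conjugation on each $\overline{\CP^2}$, isotoped to fix a ball, gives a diffeomorphism $\varphi$ of $Z$. It fixes $H^2(X)$ and negates every $e_i$. For $\s=(x,a)$ we have $\varphi^*\bar\s=(-x,a)$. By Theorem~\ref{thm:relation}(iii),
\[\Theta_{(-x,a)}(\alpha)=\pm\Theta_\s(\varphi^*\alpha).\]
Now $\varphi^*\alpha_j-\alpha_j\in2\Gamma$. So multilinearity and Theorem~\ref{thm:relation}(ii) give $\Theta_\s(\varphi^*\alpha)\equiv\Theta_\s(\alpha)$ modulo $2\,SW(\s)$. One more use of (ii) finishes the proof.
\end{proof}

Since $H^2(X;\Z)$ has no 2-torsion, $x\neq-x$ for $x\neq0$. The structures with $x\neq0$ therefore fall into pairs as in Lemma~\ref{lem:pair}.

\subsection{Proof of Proposition~\ref{prop:large}}
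Take $k=J=0$. By Lemma~\ref{lem:binom}, we can choose $b$ so that $0\leq b\leq p/2-4$ and $\binom{3p-3-2b}{p-2-b}$ is odd. By \eqref{eq:deltan}, $\delta<0\leq n$, so Theorem~\ref{thm:relation} applies.

By \eqref{eq:level}, every $\s$ with $\ell(\s)\geq0$ has $x^2\geq0$. If $x\neq0$, then Proposition~\ref{prop:valuation}(ii) and Lemma~\ref{lem:pair} show that its pair contributes a multiple of $2^{p-2}$. If $x=0$, then $\s$ is principal. By Lemma~\ref{lem:principal}, the principal structures contribute an odd multiple of $m$ in total. Since $\sum\Theta_\s=0$, we conclude that $2^{p-2}$ divides $m$.\qed

\subsection{Proof of Proposition~\ref{prop:four}}
Now $p=4$ and the form is $8E_8\oplus11H$. Take $k=5$, $b=1$ and $J=10$. Then $\delta=3$ and $n=10$, so Theorem~\ref{thm:relation} applies. The binomial coefficient in Lemma~\ref{lem:principal} is $\binom71=7$.

We first choose 43 pairs $\sigma_c,\sigma_c'\in H^2(X;\Z)$ with $\sigma_c\cdot\sigma_c'=1$ such that, for all $x$,
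\begin{equation}\label{eq:quad}
\tfrac12x^2\equiv\sum_{c=1}^{43}(x\cdot\sigma_c)(x\cdot\sigma_c')\pmod2 .
\end{equation}
For $c\leq11$, take standard bases of the summands $H$.

The quadratic form $\frac12x^2$ on $E_8/2E_8$ has Arf invariant zero, so it is a sum of four hyperbolic planes. Lift each of their bases to a pair $\sigma,\sigma'$ in $E_8$ with $\sigma$ primitive. Adding a vector of $2E_8$ to $\sigma'$, we can arrange that $\sigma\cdot\sigma'=1$. The eight summands $E_8$ give the remaining 32 pairs.

For each of the 39 indices $5\leq c\leq43$, let
\[
\alpha^{c}=\bigl(\sigma_1+e_1,\ \sigma_1'+e_1,\ \dots,\ \sigma_4+e_4,\ \sigma_4'+e_4,\ \sigma_c+e_5,\ \sigma_c'+e_5\bigr)\in\Gamma^{10}.
\]
The ten entries of $\alpha^c$ are pairwise orthogonal. Put $\Theta_\s^*=\sum_c\Theta_\s(\alpha^c)$, so that $\sum_\s\Theta^*_\s=0$. We examine this relation modulo 4. Only structures with $\ell(\s)\geq0$ and $D(\s)\geq0$ contribute, and \eqref{eq:D} then gives $x^2\geq-4$.

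\smallskip\noindent\textbf{Case 1: $\s$ is principal.}
Each factor $c_1(L)\cdot\alpha_j^c$ equals $\pm1$. There are 39 tuples, so Lemma~\ref{lem:principal} shows that the total contribution is an odd multiple of $m$.

\smallskip\noindent\textbf{Case 2: $x=0$ and $\s$ is not principal.}
Let $v$ be the number of indices $1\leq i\leq5$ with $a_i=0$. By \eqref{eq:level}, we have $v\geq1$ and $\ell(\s)\leq v$. Exactly $2v$ entries of each $\alpha^c$ are orthogonal to $c_1(L)$, and $2v>\ell(\s)$. So $\Theta^*_\s=0$ by Theorem~\ref{thm:relation}(v).

\smallskip\noindent\textbf{Case 3: $x\neq0$ and $x^2\geq-2$.}
Here $D(\s_x)>0$, so $SW(\s)$ is even by Proposition~\ref{prop:valuation}(i). By Lemma~\ref{lem:pair}, each pair contributes a multiple of 4.

\smallskip\noindent\textbf{Case 4: $x^2=-4$.}
By \eqref{eq:D}, every $a_i$ is $0$ or $-1$. Then \eqref{eq:level} gives $\ell(\s)\leq-4+5-1=0$, with equality only for $a=0$. So $\s=(x,0)$, with $\ell(\s)=D(\s)=0$. By Theorem~\ref{thm:relation}(iv), $\Theta_\s^*=C_\s\,SW(\s)\,Q(x)$, where $C_\s$ is odd and
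\[
Q(x)=\prod_{i=1}^4(x\cdot\sigma_i)(x\cdot\sigma_i')\ \cdot\ \sum_{c=5}^{43}(x\cdot\sigma_c)(x\cdot\sigma_c').
\]
If the product over $i$ is odd, then the first four terms of \eqref{eq:quad} have even sum. Since $\frac12x^2=-2$, the sum over $c\geq5$ is then even. So $Q(x)$ is always even. Moreover $Q(-x)=Q(x)$ and $SW(\s_{-x})=\pm SW(\s_x)$. Hence each pair again contributes a multiple of 4.

\smallskip
Adding the four cases, we find that an odd multiple of $m$ is divisible by 4.\qed

\appendix
\section{Two 2-adic Computations}\label{app}

\begin{lem}\label{lem:lambda}
For $p\equiv4\pmod8$, the coefficients $\lambda_i$ satisfy \eqref{eq:lambda}.
\end{lem}

\begin{proof}
Put $a=p/2+1$, so that $l+1=2a$ and $a\equiv3\pmod4$. Since $dy/du=w-w^{-1}$,
\[\lambda(y)=\frac1{2a}\frac{d}{dy}u^{2a}.\]
The classical series for the square of the inverse hyperbolic sine gives
\[u^2=y\,g(y),\qquad g(y)=\sum_{j\geq1}\frac{2(-y)^{j-1}}{j^2\binom{2j}{j}}.\]
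The coefficient of $Y^{j-1}$ in $g(4Y)$ has valuation $2j-1-2\nu(j)-s(j)$, where $s(j)$ is the sum of the binary digits of $j$. This is zero for $j=1,2$. It is positive for $j\geq3$, because $2\nu(j)+s(j)\leq2\log_2j+1$.

So $g(4Y)\equiv1+Y\pmod2$ in $\Z_{(2)}[[Y]]$. It follows that $\lambda_i=0$ for $i<a-1$, and
\[
\lambda_{a+i-1}=\frac{a+i}{2a}\,4^{-i}G_i,\qquad G_i\in\Z_{(2)},\quad G_i\equiv\binom ai\pmod2 .
\]
We need $i\leq p/2-1$. For $i\leq p/2-2$, the valuation is at least $-1-2i\geq3-p$. For $i=p/2-1$ we have $a+i=p$, so the valuation is again at least $3-p$. For $i=p/2-2$, both $a+i=p-1$ and $\binom ai=\binom a3$ are odd. Hence $\nu(\lambda_{p-2})=3-p$.
\end{proof}

\begin{lem}\label{lem:binom}
If $p\equiv4\pmod8$ and $p\geq12$, there is an integer $b$ with $0\leq b\leq p/2-4$ such that $\binom{3p-3-2b}{p-2-b}$ is odd.
\end{lem}

\begin{proof}
Put $v=p-2-b$. By Kummer's theorem, we need $p/2+2\leq v\leq p-2$ such that $v$ and $v+p+1$ have no binary digit $1$ in common. Let $T$ be the power of two with $3p/2<T<3p$. Then $16$ divides $T$, so $T\neq2p$.

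If $T<2p$, then $3p/2+2\leq T\leq2p-8$. Take $v=T-p$. This number is even and less than $T$, and $v+p+1=T+1$.

If $T>2p$, then $2p+8\leq T\leq3p-4$. Take $v=(T-p-2)/2$. Then $v+(v+p+1)=T-1$.

In both cases $v$ lies in the required range, and the binary digits are disjoint.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Baraglia} D. Baraglia, \emph{The mod 2 Seiberg--Witten invariants of spin structures and spin families}, arXiv:2303.06883.
\bibitem{Bauer} S. Bauer, \emph{Refined Seiberg--Witten invariants}, arXiv:math/0312523.
\bibitem{BF} S. Bauer and M. Furuta, \emph{A stable cohomotopy refinement of Seiberg--Witten invariants: I}, Invent. Math. 155 (2004).
\bibitem{CS} J. Cheeger and J. Simons, \emph{Differential characters and geometric invariants}, Lecture Notes in Math. 1167, Springer, 1985.
\bibitem{Don83} S. Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. 18 (1983).
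\bibitem{Don86} S. Donaldson, \emph{Connections, cohomology and the intersection forms of 4-manifolds}, J. Differential Geom. 24 (1986).
\bibitem{Don87} S. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. 26 (1987).
\bibitem{DK} S. Donaldson and P. Kronheimer, \emph{The Geometry of Four-Manifolds}, Oxford, 1990.
\bibitem{FKLM} P. Feehan, P. Kronheimer, T. Leness and T. Mrowka, \emph{$PU(2)$ monopoles and a conjecture of Mari\~no, Moore, and Peradze}, Math. Res. Lett. 6 (1999).
\bibitem{FL1} P. Feehan and T. Leness, \emph{$PU(2)$ monopoles I: Regularity, Uhlenbeck compactness, and transversality}, J. Differential Geom. 49 (1998).
\bibitem{FL2} P. Feehan and T. Leness, \emph{$PU(2)$ monopoles II: Top-level Seiberg--Witten moduli spaces and Witten's conjecture in low degrees}, J. Reine Angew. Math. 538 (2001).
\bibitem{FL3} P. Feehan and T. Leness, \emph{An $SO(3)$-monopole cobordism formula relating Donaldson and Seiberg--Witten invariants}, Mem. Amer. Math. Soc. 256 (2018), no.~1226.
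\bibitem{FS} R. Fintushel and R. Stern, \emph{Immersed spheres in 4-manifolds and the immersed Thom conjecture}, Turkish J. Math. 19 (1995).
\bibitem{Freed} D. Freed, \emph{Classical Chern--Simons theory}, I, Adv. Math. 113 (1995); II, Houston J. Math. 28 (2002).
\bibitem{FU} D. Freed and K. Uhlenbeck, \emph{Instantons and Four-Manifolds}, Springer, 1984.
\bibitem{Freedman} M. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).
\bibitem{Furuta} M. Furuta, \emph{Monopole equation and the $\frac{11}{8}$-conjecture}, Math. Res. Lett. 8 (2001).
\bibitem{FK} M. Furuta and Y. Kametani, \emph{Equivariant maps between sphere bundles over tori and $KO$-degree}, arXiv:math/0502511.
\bibitem{HLSX} M. Hopkins, J. Lin, X. D. Shi and Z. Xu, \emph{Intersection forms of spin 4-manifolds and the $\Pin$-equivariant Mahowald invariant}, Comm. Amer. Math. Soc. 2 (2022). Numbering as in arXiv:1812.04052.
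\bibitem{Iversen} B. Iversen, \emph{Cohomology of Sheaves}, Springer, 1986.
\bibitem{KM} P. Kronheimer and T. Mrowka, \emph{Embedded surfaces and the structure of Donaldson's polynomial invariants}, J. Differential Geom. 41 (1995).
\bibitem{MMP} M. Mari\~no, G. Moore and G. Peradze, \emph{Superconformal invariance and the geography of four-manifolds}, Comm. Math. Phys. 205 (1999).
\bibitem{Matsumoto} Y. Matsumoto, \emph{On the bounding genus of homology 3-spheres}, J. Fac. Sci. Univ. Tokyo 29 (1982).
\bibitem{MS} J. Morgan and Z. Szab\'o, \emph{Homotopy $K3$ surfaces and mod 2 Seiberg--Witten invariants}, Math. Res. Lett. 4 (1997).
\bibitem{PT} V. Pidstrigach and A. Tyurin, \emph{Localisation of Donaldson invariants along the Seiberg--Witten classes}, arXiv:dg-ga/9507004.
\bibitem{Schmidt} B. Schmidt, \emph{Spin 4-manifolds and $\Pin$-equivariant homotopy theory}, Ph.D. thesis, Bielefeld, 2003.
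\bibitem{Uh82} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982).
\bibitem{Uh85} K. Uhlenbeck, \emph{The Chern classes of Sobolev connections}, Comm. Math. Phys. 101 (1985).
\bibitem{Wehrheim} K. Wehrheim, \emph{Uhlenbeck Compactness}, European Mathematical Society, 2004.
\end{thebibliography}

\end{document}
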